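\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{ntn}[thm]{Notation}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb{C}} \nc{\bQ}{\mathbb{Q}} \nc{\bZ}{\mathbb{Z}} \nc{\bR}{\mathbb{R}}
\nc{\bP}{\mathbb{P}} \nc{\bH}{\mathbb{H}} \nc{\bI}{\mathbb{I}} \nc{\bGm}{\mathbb{G}_m}
\nc{\cA}{\mathcal{A}} \nc{\cB}{\mathcal{B}} \nc{\cD}{\mathcal{D}} \nc{\cE}{\mathcal{E}}
\nc{\cH}{\mathcal{H}} \nc{\cO}{\mathcal{O}} \nc{\cT}{\mathcal{T}} \nc{\cU}{\mathcal{U}}
\nc{\cX}{\mathcal{X}} \nc{\cY}{\mathcal{Y}} \nc{\cK}{\mathcal{K}}
\nc{\fA}{\mathfrak{A}} \nc{\fa}{\mathfrak{a}}
\nc{\reg}{\mathrm{reg}} \nc{\Sha}{\mathrm{Sha}} \nc{\Sel}{\mathrm{Sel}}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\Proj}{Proj}
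\DeclareMathOperator{\Lie}{Lie} \DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord} \DeclareMathOperator{\dv}{div}

\begin{document}
\title{On the finiteness of conical Lagrangian fibrations and Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that symplectic varieties of a given dimension with a projective $\bGm$-equivariant Lagrangian fibration over an affine cone have finitely many homeomorphism types. We do not bound the polarisation, and we assume neither that there is a section nor that the base is smooth. Once a flat abelian factor is fixed, these fibrations lie in finitely many algebraic families. The theorem applies to parabolic Hitchin systems with generic weights, simultaneously for all semisimple groups and all curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hitchin map \cite{Hitchin} makes a moduli space of strongly parabolic Higgs bundles into an integrable system over an affine cone \cite{BKV}. Baraglia and Kamgarpour \cite{BK} computed its image for the classical groups and $G_2$, and found that the image can be singular. Behind such computations lies a classification problem: which integrable systems occur in a given dimension? See \cite{Boalch} for this question in non-abelian Hodge theory and \cite{AM2} for its counterpart in Seiberg--Witten theory. The dimension does not bound the group, since middle convolution realises one and the same surface in arbitrarily large rank.

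We prove that only finitely many spaces occur in each dimension, up to homeomorphism. The proof uses neither the group nor the curve. It applies to every fibration with the general shape of a Hitchin map. We first describe this shape and state our result on the base.

\subsection{Main result on the base}
All varieties are over $\bC$. A normal variety has \emph{symplectic singularities} \cite{Beauville} if its smooth locus carries a symplectic form which extends to a regular form on a resolution. Such a variety has canonical, hence rational, singularities.

\begin{defe}\label{d:conical}
A \emph{conical system} of rank $r\geq1$ is a $\bGm$-equivariant projective morphism $h:M\to B$ of normal varieties, with $h_*\cO_M=\cO_B$, such that:
\begin{enumerate}
\item $B=\Spec R$ has dimension $r$, where $R=\bigoplus_{j\geq0}R_j$ and $R_0=\bC$;
\item $M$ has symplectic singularities, and its form $\sigma$ has weight $\ell>0$;
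\item every fibre has dimension $r$, and the general fibre is a Lagrangian abelian variety contained in $M^{\reg}$.
\end{enumerate}
We write $0\in B$ for the vertex.
\end{defe}

For a parabolic Hitchin system, $\ell=1$ and $B$ is the finite cover of the image given by Stein factorisation; see \S\ref{ss:hitchin}. Larger weights occur for Higgs fields with irregular poles.

\begin{ntn}\label{n:bounded}
A collection of varieties, morphisms, abelian schemes, or finite diagrams of these is \emph{bounded} if each member is isomorphic to a fibre of a single family over a scheme of finite type. We use two standard facts without comment.

First, a bounded collection of varieties with marked subvarieties has finitely many topological types, and its smooth members have finitely many diffeomorphism types. Second, boundedness passes to irreducible components, to normalisations, to finite \'etale covers of bounded degree, and to normalisations in such covers of bounded open subsets.
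\end{ntn}

\begin{thm}\label{t:base}
For each $r$ there are integers $N$ and $q$ such that the following holds for conical systems of rank $r$.
\begin{enumerate}
\item There is an effective $\bGm$-invariant $\bQ$-divisor $\Delta$ such that $(B,\Delta)$ is klt and $q(K_B+\Delta)\sim0$.
\item The stabiliser in $\bGm$ of any point $b\neq0$ has order dividing $N\ell$.
\item The bases $B$ form a bounded collection.
\end{enumerate}
\end{thm}

\subsection{Main global result}

\begin{thm}\label{t:main}
For each $r$, the total spaces $M$ of conical systems of rank $r$ have finitely many homeomorphism types. The smooth ones have finitely many diffeomorphism types.
\end{thm}

\begin{exam}
Both the cone and the Lagrangian fibration are needed, already for surfaces. Elliptic surfaces over affine curves can have fibres of type $I_n$ for any $n$. The resolutions of the $A_n$ singularities are symplectic and equivariantly projective over cones. In both cases $b_2$ is unbounded.
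\end{exam}

The spaces $M$ do not form a bounded collection, because $T^*A$ is a conical system for every abelian variety $A$. We show that this is the only obstruction.

Let $B^\circ$ be the set of smooth points $b\neq0$ over which $h$ is smooth, and let $\Lambda$ be the local system $H_1(M_b,\bZ)$ on $B^\circ$. Let $\Lambda_0\subseteq\Lambda$ be the invariants of the kernel of $\pi_1(B^\circ)\to\pi_1(B^{\reg})$. The regional fundamental group of a klt singularity is finite \cite{Braun}, so $\pi_1(B^{\reg})$ is finite by Theorem \ref{t:base}. By the theorem of the fixed part, $\Lambda_0$ defines an abelian subvariety $A_0$ of each smooth fibre, whose isomorphism class is independent of the fibre. We call $A_0$ the \emph{flat part} of the system.

\begin{thm}\label{t:bounded}
Let $\fA$ be a finite set of abelian varieties. The conical systems of rank $r$ with flat part in $\fA$ form a bounded collection of morphisms $h:M\to B$. In particular, this holds for the systems with trivial flat part.
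\end{thm}

\begin{cor}\label{c:hitchin}
Let $G$ range over all connected semisimple groups and $X$ over all smooth projective curves. Consider all parabolic structures with rational weights for which every semistable strongly parabolic $G$-Higgs bundle is stable. For each $r$, the $2r$-dimensional connected components of the resulting moduli spaces have finitely many homeomorphism types.
\end{cor}

In particular, their Betti numbers are bounded in terms of $r$. By non-abelian Hodge theory \cite{BGM}, the same holds for the corresponding character varieties.

\begin{rem}
Earlier results on Hitchin systems work with residue data. For $\mathrm{GL}_n$ on $\bP^1$, Oshima \cite{Oshima} showed that there are finitely many spectral types of each dimension up to middle convolution. Lennen \cite{Lennen} compares rank and dimension for linear, orthogonal and symplectic local systems with three punctures.

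The recent preprint \cite{Fin} proves a finiteness theorem for leaves of logarithmic Hitchin systems. We have not compared its hypotheses with ours in detail, and we claim no priority for the part of Corollary \ref{c:hitchin} that it covers. Theorems \ref{t:main} and \ref{t:bounded} do not assume that $M$ is a moduli space of any kind.
\end{rem}

\begin{rem}
Theorem \ref{t:main} is a non-compact counterpart of the theorem of Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} on Lagrangian fibrations of projective primitive symplectic varieties. We follow their plan: bound the base, then the polarisation by Zarhin's trick, then the torsor, and finally the birational model as in \cite{FHS}.

The new input is the Liouville form of the $\bGm$-action. It bounds the base, and it shows that monodromy-invariant $(2,0)$-classes come only from the flat part. The flat part is then handled by a splitting of $M$. Theorem \ref{t:base}(2) adapts the argument of \cite{AM1,CC} that scaling dimensions are governed by monodromy eigenvalues. Our bounds are not effective.
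\end{rem}

\section{Local results}\label{s:local}

\subsection{Setup}
Let $h:M\to B$ be a conical system of rank $r$. Fix an equivariant projective resolution $\tilde M\to M$ which is an isomorphism over $B^\circ$, and whose reduced fibre over $0$ is a simple normal crossing divisor. Write $\tilde h:\tilde M\to B$.

Let $A\to B^\circ$ be the abelian scheme of translations of the fibres. Let $V=R^1h_*\bQ$ on $B^\circ$, with Hodge bundle $F^1=(\Lie A)^*$. A polarisation of $A$ identifies $V$ with $\Lambda_\bQ$ and defines Hodge norms. Two polarisations differ by a flat endomorphism, so their norms are uniformly equivalent.

For $f\in R$, let $X_f$ be the Hamiltonian vector field, with $\sigma(\cdot,X_f)=df$. The map $df\mapsto X_f$ is an isomorphism $\Omega^1_{B^\circ}\simeq\Lie A$. Let $\xi$ be the vector field generating the $\bGm$-action, and let $\lambda=\ell^{-1}\iota_\xi\sigma$. Then $d\lambda=\sigma$. By restriction to the fibres we regard $\lambda$ as a section of $F^1$. For $f$ homogeneous and $v$ a vector field on $B^\circ$, we have
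\begin{equation}\label{e:lambda}
\lambda(X_f)=\frac{\deg f}{\ell}\,f,\qquad (\nabla_v\lambda)(X_f)=v(f).
\end{equation}
Here $\nabla$ is the Gauss--Manin connection, and $v\mapsto\nabla_v\lambda$ is the isomorphism $T_{B^\circ}\simeq F^1$ given by contraction with $\sigma$.

\begin{lem}\label{l:norms}
Let $C\subset B$ be compact. Then $\|X_f\|$ and $\|\lambda\|$ are bounded on $C\cap B^\circ$. If $0\notin C$, then $\|\lambda\|$ is also bounded away from zero there.
\end{lem}
\begin{proof}
Embed $M$ in some $\bC^a\times\bP^{a'}$, and let $\omega$ be the restriction of the product K\"ahler form. By normality, $X_f$ is a derivation of $\cO_M$. So $|X_f|_\omega$ is bounded on the compact set $h^{-1}(C)$. The Hodge metric on $\Lie A_b$ is the average of $\omega$ over translations. This bounds $\|X_f\|$.

Both $\xi$ and $\sigma$ are regular on $\tilde M$, hence so is $\lambda$. Up to a constant, $\|\lambda\|^2$ is $\int_{M_b}i\lambda\wedge\bar\lambda\wedge\omega^{r-1}$. For $b\in C$ this is at most a constant times $\int_{M_b}\tilde\omega^r$, where $\tilde\omega$ is a K\"ahler form on $\tilde M$. The last integral does not depend on $b$.

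The lower bound follows from \eqref{e:lambda}, since near each $b\neq0$ some homogeneous $f$ of positive degree is invertible.
\end{proof}

\subsection{Modular forms}\label{ss:modular}
Fix $N$ divisible by the order of every root of unity of degree at most $2r$ over $\bQ$. Let $\cA_{8r}$ be the coarse moduli space of principally polarised abelian varieties of dimension $8r$. Fix a multiple $k$ of $N$ such that the Siegel modular forms of weight $k$ embed the Satake compactification of $\cA_{8r}$, and such that the cusp forms of weight $k$ have no common zero on $\cA_{8r}$. Put $q=8k$. These integers depend only on $r$.

Choose any polarisation of $A$. Zarhin's trick \cite{Zarhin} gives a principal polarisation of
\[
Z=(A\times A^\vee)^4.
\]
We have $\det\Lie Z\simeq K_{B^\circ}^{\otimes8}$. So a modular form $F$ of weight $k$ defines a section $s_F$ of $-qK_{B^\circ}$, of weight $-qr\ell$. In local coordinates $x_1,\dots,x_r\in R$, put $J=\|X_{x_1}\wedge\dots\wedge X_{x_r}\|$. Then
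\begin{equation}\label{e:J}
|s_F(dx^{\otimes q})|=c\,\|F\|\,J^q,\qquad h_*|\sigma^r|^2=c'J^{-2}|dx|^2,
\end{equation}
where $\|F\|$ is the Petersson norm and $c,c'$ are positive constants.

\begin{prop}\label{p:modular}
\begin{enumerate}
\item Each $s_F$ extends to a section of $-qK_B$. If $F$ is a cusp form, then $s_F$ vanishes along every prime divisor around which $\Lambda$ has non-trivial monodromy.
\item For general $F$, the pair $(B,\frac1q\dv s_F)$ is klt.
\item Suppose that a prime divisor of $M$ dominates a prime divisor $D$ of $B$ with multiplicity $m$. Then $m\leq q$. If some $s_F$ does not vanish along $D$, then $m=1$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Restrict to a disc transverse to a prime divisor at a general point. Pass to the smallest cyclic cover on which the monodromy is unipotent. There $A$ and $Z$ extend to semi-abelian schemes. By Lemma \ref{l:norms} and the norm estimates of \cite{Schmid}, the $X_{x_i}$ extend to sections of the Lie algebra. The form $F$ extends to a section of the $k$th power of the Hodge line bundle \cite{FC}. So $s_F$ has no pole.

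Suppose that the cover is non-trivial. Its Galois group acts non-trivially on the limit mixed Hodge structure, and hence on the Lie algebra of the special fibre. The $X_{x_i}$ are invariant, so they are linearly dependent there and $s_F$ vanishes. If instead the monodromy is unipotent and non-trivial, then the special fibre has a toric part, and cusp forms vanish on it.

(2) Let $F_i$ be a basis of the modular forms of weight $k$. They have no common zero on a toroidal compactification, and the Hodge metric on the extended line bundle is locally bounded below. So $\sum\|F_i\|^2$ has a positive lower bound. By \eqref{e:J}, the measure $(\sum|s_{F_i}|^2)^{-1/q}$ is at most a constant times $h_*|\sigma^r|^2$. The latter has finite mass on compact subsets of $B$, because $\sigma^r$ is regular on $\tilde M$.

On a log resolution of $B$ and of this linear system of anti-pluricanonical sections, the fixed part therefore has all coefficients less than $q$. Bertini's theorem gives (2).

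(3) Let $x_1$ be a local equation of $D$. Near a general point of the given divisor of $M$ we can write $x_1=u^m$, where $u,x_2,\dots,x_r$ are part of a coordinate system. As $\sigma^r$ does not vanish there, $h_*|\sigma^r|^2$ is at least a constant times $|x_1|^{2/m-2}|dx|^2$. Since $\|F\|$ grows at most logarithmically, \eqref{e:J} gives $\ord_Ds_F\geq q(1-1/m)$ for all $F$. For general $F$ we have $\ord_Ds_F\leq q-1$ by (2). Both claims follow.
\end{proof}

\subsection{Flat two-forms}
The local system $V$ is semisimple. Write $V=V_0\oplus V_1$, where $V_0$ corresponds to $\Lambda_0$ and $V_1$ is the sum of the remaining isotypic components. The next lemma says that $V_1$ is of Picard type in the terminology of \cite{EFGMS}.

\begin{lem}\label{l:picard}
Every flat section of $\wedge^2V_1$ over $B^\circ$ has type $(1,1)$.
\end{lem}
\begin{proof}
The $(2,0)$-component $\beta$ of a flat section is flat, by the theorem of the fixed part. Let $W$ be the image of $\beta:V_{1,\bC}^*\to V_{1,\bC}$. It is a local system contained in $F^1$, so it is unitary. It is also symplectic, by means of $\beta$. It suffices to show that $W$ has trivial monodromy around every prime divisor of $B$. Indeed, then $W\subseteq V_{0,\bC}$, and so $W=0$.

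Suppose that the monodromy around $\{x_1=0\}$ is non-trivial. Being unitary and symplectic, it has two orthonormal eigenvectors $w_1,w_2$ with eigenvalues different from $1$. Let $z_j=\langle\lambda,w_j\rangle$, where the bracket is the flat Hermitian form of the polarisation. These are multivalued holomorphic functions with non-trivial multipliers, and they are bounded by Lemma \ref{l:norms}. Hence $z_j=x_1^{e_j}g_j$ with $e_j>0$ and $g_j$ holomorphic. In particular, $\partial z_j/\partial x_i\to0$ as $x_1\to0$, for $i\geq2$.

Define multivalued vector fields $v_1,v_2$ by $\nabla_{v_l}\lambda=w_l$. Then $v_l(z_j)=\delta_{jl}$. Moreover $v_l(x_i)=w_l(X_{x_i})$ is bounded, by \eqref{e:lambda} and Lemma \ref{l:norms}. Therefore
\[
\delta_{jl}=\frac{\partial z_j}{\partial x_1}\,v_l(x_1)+o(1).
\]
So the $2\times2$ identity matrix is a limit of matrices of rank at most one, which is impossible.
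\end{proof}

\section{Proof of Theorem \ref{t:base}}

Part (1) is Proposition \ref{p:modular}(2), with $\Delta=\frac1q\dv s_F$ for a general $F$. In particular, $B$ has rational singularities.

\subsection{Stabilisers}
Let $\mu_e$ be the stabiliser of $b\neq0$. Choose a $\mu_e$-equivariant resolution $\pi:\tilde B\to B$ such that $E=\pi^{-1}(b)_{\mathrm{red}}$ has simple normal crossings. The surjection $H^i(E,\bC)\to H^i(E,\cO_E)$ factors through the stalk of $R^i\pi_*\cO$, so $H^i(E,\cO_E)=0$ for $i>0$. By the holomorphic Lefschetz theorem, $\mu_e$ has a fixed point on $E$.

At this point choose coordinates $y_i$ on which $\mu_e$ acts with weights $a_i\in\{1,\dots,e\}$. For general constants $c_i$, the arc $y_i=c_it^{a_i}$ gives a $\mu_e$-equivariant map from a small disc to $B$. It sends $0$ to $b$ and the punctured disc into $B^\circ$.

The pullback of $V$ descends to the punctured disc with coordinate $u=t^e$. The eigenvalues of its monodromy are $N$th roots of unity. The section $t^{-\ell}\lambda$ is $\mu_e$-invariant, so it descends too. By Lemma \ref{l:norms}, its norm is comparable to $|u|^{-\ell/e}$. On the other hand, a holomorphic section of moderate growth has norm $|u|^\nu$ up to powers of $\log|u|$, for some $\nu\in\frac1N\bZ$ \cite{Schmid}. So $e$ divides $N\ell$. This proves (2).

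\subsection{Boundedness of the base}
We prove (3) in a stronger form.

\begin{prop}\label{p:base}
For each conical system of rank $r$, choose a polarisation of $A$. Then one can choose smooth dense open subsets $U\subseteq B$ such that:
\begin{enumerate}
\item $A$ extends to a polarised abelian scheme over $U$;
\item every divisor of $M$ dominating a divisor of $U$ has multiplicity one;
\item the triples consisting of $B$, $U$ and the period map $U\to\cA_{8r}$ of $Z$ are bounded.
\end{enumerate}
\end{prop}
\begin{proof}
If $r=1$, then $B$ is the affine line and the period map is constant, so we take $U=B\setminus\{0\}$. Let $r\geq2$, and let $p:B\setminus\{0\}\to P=\Proj R$ be the quotient. Let $e_0$ be the order of the kernel of the action on $B$. For a prime divisor $E$ of $P$, let $e_0e_E$ be the order of the generic stabiliser along $p^{-1}(E)$, and let $\delta_E$ be the coefficient of $p^{-1}(E)$ in $\Delta$. Put
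\[
\Delta_P=\sum_E\Big(1-\frac{1-\delta_E}{e_E}\Big)E.
\]
Locally, $(P,\Delta_P)$ is a crepant finite quotient of a slice of $(B,\Delta)$. So it is klt.

By Theorem \ref{t:base}(2), every stabiliser on $B\setminus\{0\}$ has order dividing $qr\ell$. Hence $H=\cO_P(qr\ell)$ is an ample line bundle. Let $f$ be a local generator of $H$. Then $(fs_F)^{-1}$ is a $\bGm$-invariant rational $q$-canonical form. Its contraction with $\xi$ descends to a rational $q$-canonical form on an open subset of $P$, with divisor $-q\Delta_P$. Thus $q\Delta_P$ is integral and
\[
-q(K_P+\Delta_P)\sim H.
\]
Projective klt pairs of fixed dimension for which $-q(K+\Delta)$ is an ample Cartier divisor are bounded \cite[Corollary 1.8]{HMX}. The displayed formula then bounds the degrees of $H$ and $\Delta_P$. By \cite{Kollar2}, the multiple $aH$ is very ample for some $a$ depending only on $r$. So the normalised cones
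\[
B^\flat=\Spec\bigoplus_jH^0(P,jaH)=B/\mu_{aqr\ell}
\]
are bounded.

Next we bound the degree $aqr\ell/e_0$ of $B\to B^\flat$. Since $q\Delta_P$ is integral and $\Delta_P$ has coefficients less than $1$, we have $e_E\leq q$. A homogeneous rational function of degree $e_0$ therefore has divisor $p^*L$ with $q!\,L$ integral, and $(qr\ell/e_0)L\sim_\bQ H$. Hence
\[
qr\ell/e_0\leq q!\;H\cdot(aH)^{r-2}.
\]

Choose a cusp form $F'$ with $s_{F'}\neq0$. For every modular form $F''$ of weight $k$, the ratio $F''/F$ is a rational function on $P$ whose polar divisor is at most $q\Delta_P$. Remove the supports of $\Delta_P$ and $\dv(F'/F)$ from $P^{\reg}$, and let $U$ be the preimage in $B\setminus\{0\}$ of what remains. The removed divisors have bounded degree. By purity, $U$ is smooth and $B\to B^\flat$ is \'etale on $U$. So the pairs $(B,U)$ are bounded. The period map is given by the ratios $F''/F$, which have bounded degree. This proves (3).

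The section $s_{F'}$ has no zero on $U$. By Proposition \ref{p:modular}, this gives (2) and shows that $\Lambda$ extends over $U$. The variation of Hodge structure then extends as well, which gives (1).
\end{proof}

\section{Results for the generic fibre}\label{s:generic}

In this section and the next, we consider conical systems of rank $r$ whose flat part lies in a fixed finite set $\fA$.

\subsection{The polarisation}
The following argument is modelled on \cite[\S4]{EFGMS}.

\begin{prop}\label{p:abelian}
One can choose the polarisations and the open sets $U$ of Proposition \ref{p:base} so that the triples $(B,U,A)$, with $A$ polarised, are bounded.
\end{prop}
\begin{proof}
We begin with an observation. Suppose that abelian schemes over bounded bases $U$ have a fixed dimension and polarisation type. Suppose also that their period maps become bounded after composition with a fixed quasi-finite morphism. Then the abelian schemes are bounded.

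Indeed, the \'etale covers $\tilde U\to U$ which parametrise a fixed fine level structure are bounded. The graph of the map from $\tilde U$ to the fine moduli space is a union of components of a bounded fibre product. The abelian scheme is the quotient of the pullback of the universal family by the finite group of changes of level structure.

Now start with arbitrary polarisations. By the observation and Proposition \ref{p:base}, the triples $(B,U,Z)$ are bounded. Consider the group $\pi_1(U)$, together with the meridians of the divisors of $B$ outside $U$ and the representation on $H_1(Z_b,\bZ)$. These data have finitely many isomorphism types. The representation is rationally semisimple and contains $\Lambda$ as a direct summand. By the Jordan--Zassenhaus theorem, there are finitely many possibilities for $\Lambda$.

These data determine the decomposition $V=V_0\oplus V_1$. So the corresponding isogeny from the product of two abelian subschemes onto $A$ has bounded degree. It suffices to bound a polarisation on each factor.

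The first factor is a twist of $A_0\in\fA$ by a finite subgroup of $\Aut(A_0)$. An arithmetic group has finitely many conjugacy classes of finite subgroups, and we fix an invariant polarisation for each class.

For the second factor, consider the real vector space of invariant alternating forms on its lattice. By Lemma \ref{l:picard}, all of them have type $(1,1)$. So the positive forms make up a connected component of the set of non-degenerate forms. This set depends only on the lattice with its monodromy, and it has finitely many components. We fix an integral form in each.

Thus $A$ has a polarisation of bounded degree. Apply Proposition \ref{p:base} again with this polarisation. For a fixed polarisation type, Zarhin's construction is a quasi-finite morphism of moduli spaces, because an abelian variety has finitely many direct factors and finitely many polarisations of given degree, up to isomorphism. The observation now applies to $A$.
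\end{proof}

\subsection{Divisor classes}

\begin{lem}\label{l:hodge}
Let $Y$ be a smooth variety, projective over $B$, with the same generic fibre as $M$. Then $H^2(Y,\bQ)$ is pure of weight $2$. Any class in it whose restriction to a general fibre has type $(1,1)$ is the class of a $\bQ$-divisor.
\end{lem}
\begin{proof}
A proper birational morphism of smooth varieties changes $H^2$ only by classes of exceptional divisors. So we may take $Y=\tilde M$. Let $E$ be its reduced fibre over $0$. Since $\bGm$ contracts $B$ to $0$, restriction gives $H^2(\tilde M)\simeq H^2(E)$. As $\tilde M$ is smooth and $E$ is projective, this group is pure.

The $(0,2)$-component of a class $\alpha$ is its image in $H^2(E,\cO_E)$. This map factors through
\[
H^2(\tilde M^{\mathrm{an}},\cO)=H^0(B^{\mathrm{an}},R^2\tilde h_*\cO).
\]
Since $M$ has rational singularities and $\omega_M\simeq\cO_M$, we have $R^2\tilde h_*\cO\simeq R^2\tilde h_*\omega_{\tilde M}$. This sheaf is torsion-free by \cite{Kollar1}. So if $\alpha$ has type $(1,1)$ on the general fibre, then it is a Hodge class. It lifts to a Hodge class on a smooth compactification, and the Lefschetz theorem on $(1,1)$-classes applies.
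\end{proof}

\subsection{The torsor}

\begin{prop}\label{p:torsor}
The generic fibre of $h$ extends to a projective $A$-torsor $T\to U$, in such a way that the quadruples $(B,U,A,T)$ are bounded.
\end{prop}
\begin{proof}
Let $K=\bC(B)$, and let $\tau\in H^1(K,A)$ be the class of the generic fibre. For a prime divisor $D$ of $B$, let $K_D$ be the fraction field of the strict henselisation at $D$. Put
\[
\Sha=\ker\Big(H^1(K,A)\to\prod_DH^1(K_D,A)\Big).
\]
A divisor of multiplicity $m$ over $D$ gives a point of the generic fibre over an extension of $K_D$ of degree $m$. So $q!\,\tau\in\Sha$ by Proposition \ref{p:modular}(3). For the same reason, $\tau$ is trivial over $K_D$ whenever $D$ meets $U$.

We claim that $\Sha$ is finite of bounded order. The N\'eron model shows that $A(K_D)$ has a divisible subgroup of finite index, so $A(K_D)\otimes\bQ/\bZ=0$. The Kummer sequence and purity of the branch locus give an exact sequence
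\[
0\to A(K)\otimes\bQ/\bZ\to\Sel(\bQ/\bZ)\to\Sha\to0.
\]
Here, for an abelian group $C$, we put
\[
\Sel(C)=\ker\Big(H^1(U,\Lambda\otimes C)\to\bigoplus_{D\subseteq B\setminus U}H^1(I_D,\Lambda\otimes C)\Big),
\]
where $I_D\simeq\bZ$ acts through a meridian of $D$.

The maximal divisible subgroup of $\Sel(\bQ/\bZ)$ is the image of $\Sel(\bQ)$. Its index is finite and depends only on the topological type of $(B,U,\Lambda)$, so it is bounded. To prove the claim, it remains to show that the classes of rational sections of $A$ span $\Sel(\bQ)$.

Under $\Lambda_\bQ\simeq V$, the group $\Sel(\bQ)$ is the intersection cohomology group $IH^1(B,V)$, because removing a closed set of codimension two does not change $IH^1$. By the decomposition theorem \cite{BBD}, each $c\in IH^1(B,V)$ is the Leray class of some $\alpha\in H^2(\tilde M,\bQ)$ which vanishes on the general fibre. By Lemma \ref{l:hodge}, a multiple of $\alpha$ is the class of a line bundle. This bundle defines a rational section of $A^\vee$ whose class is a non-zero multiple of $c$. As $A^\vee$ is isogenous to $A$, the claim follows.

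Hence $\tau$ has bounded order $n$. Lift it to $H^1(K,A[n])$. If $D$ meets $U$, then the restriction of the lift to $K_D$ lies in $A(K_D)/n$, which vanishes by good reduction. So the lift is an $A[n]$-torsor over $U$. There are finitely many such torsors for each $(U,A)$, and as \'etale covers of bounded degree they form a bounded collection. Let $T$ be the induced $A$-torsor.
\end{proof}

\section{Proof of the main boundedness result}

\subsection{Finiteness of models}
The next statement is a form of the cone conjecture for abelian fibrations; compare \cite[\S8]{EFGMS}. We give the argument because we need the group in it to be finitely generated.

\begin{prop}\label{p:models}
Let $\cX\to\cB$ be a projective surjective morphism onto a normal affine variety. Suppose that $\cX$ is $\bQ$-factorial and terminal, that $K_\cX\sim_\bQ0$ over $\cB$, and that the generic fibre is a torsor under an abelian variety. Then there are a finitely generated group $\Gamma$ of pseudo-automorphisms of $\cX$ over $\cB$, and finitely many birational contractions $\varphi_i:\cX\dashrightarrow\cX_i$ over $\cB$, such that the ample model of every relatively big $\bQ$-divisor is $\varphi_i\circ g$ for some $i$ and some $g\in\Gamma$.
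\end{prop}
\begin{proof}
Let $\cK=\bC(\cB)$. Let the generic fibre $\cX_\eta$ be a torsor of order $n$ under $A_\eta$. Since $\cX$ is a terminal minimal model, automorphisms of $\cX_\eta$ are pseudo-automorphisms of $\cX$.

The automorphisms of $A_\eta$ congruent to $1$ modulo $n$ fix the class of the torsor, so they lift to $\cX_\eta$. They form an arithmetic group, which is finitely generated. By reduction theory there are nef classes $\theta_1,\dots,\theta_a$ in $\mathrm{NS}(A_\eta)_\bQ$ such that the translates of their cone under this group cover the ample cone \cite{PS}. This uses only the endomorphism algebra with its Rosati involution, so it holds over $\cK$. A nef class is pulled back from an ample class on a quotient of $\cX_\eta$. So each $\theta_i$ is represented by an effective $\bQ$-divisor $L_i$.

By the Lang--N\'eron theorem, there are points $y_1,\dots,y_\rho$ which generate $A_\eta(\cK)$ modulo the constant part. Let $\Gamma$ be generated by the translations $t_{y_j}$ and by lifts of generators of the arithmetic group.

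Let $\cD$ be a relatively big $\bQ$-divisor. After applying an element of $\Gamma$, its class on $\cX_\eta$ is an ample class $\theta=\sum c_i\theta_i$ with $c_i\geq0$. The expression $\phi_L(y)=t_y^*L-L$ is bilinear in $y$ and in the class of $L$, and $\phi_\theta$ is a rational multiple of an isogeny. Therefore
\[
\cD|_{\cX_\eta}\sim_\bQ\sum_ic_i\big(L_i+\phi_{L_i}(y)\big)
\]
for some $y\in A_\eta(\cK)_\bQ$.

After a translation in $\Gamma$, we may assume that $y\equiv\sum a_jy_j$ modulo the constant part, with $0\leq a_j\leq1$. Such a sum is a convex combination of the points $y_J=\sum_{j\in J}y_j$. The constant part is connected, so it contributes only a divisor which is numerically equivalent to a vertical one. Hence, up to vertical divisors, $\cD$ is numerically a non-negative combination of the closures of the finitely many divisors $t_{y_J}^*L_i$.

Choose vertical prime divisors whose classes span all vertical classes in $N^1(\cX/\cB)$, and a non-zero function on $\cB$ vanishing on their images. The components of its divisor on $\cX$ span the vertical classes, and they satisfy a relation with positive coefficients. So they generate the vertical classes as a cone.

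We have found finitely many effective divisors such that the $\Gamma$-translates of their cone contain every relatively big rational class. Scale them so that every $\Theta$ in their convex hull gives a klt pair $(\cX,\Theta)$. Effective divisors on abelian varieties are semiample, so these pairs have good minimal models over $\cB$ by \cite[Theorem 2.12]{HX}.

By \cite[Theorem 3.4]{SC}, in the form proved in \cite[\S2.3]{LZ}, the convex hull is a finite union of relatively open polytopes, on each of which there is a common weak log canonical model. That proof requires good minimal models only on the general fibres of $\cX\to\cB$ and of the intermediate Iitaka fibrations; see the remark following it. Here those fibres are birationally abelian varieties with effective boundaries, so the requirement is met.

On each open polytope, the semiample divisors $K+\Theta$ vanish on the same curves, and so they have the same ample model. Finally, the ample model of a big divisor depends only on the ray of its numerical class. This proves the proposition.
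\end{proof}

\subsection{Proof of Theorem \ref{t:bounded}}
By Proposition \ref{p:torsor}, there is a family $\cT\to\cU\subseteq\cB\to S$ of finite type which contains all the quadruples $(B,U,A,T)$. Let $S'\subseteq S$ be the set of points which arise from our conical systems.

By Noetherian induction, we may assume that $S$ is irreducible and that $S'$ is dense. We may also replace $S$ by a dense open subset or by a finite \'etale cover. In particular, we take $S$ smooth and affine, and $\cB$ normal and affine. Choose a smooth variety $\cY\supseteq\cT$ which is projective over $\cB$. Shrink $S$ so that $\cY$ has a smooth relative compactification with relative normal crossing boundary, and so that $(\cB,\cB^{\reg},\cU)$ is topologically locally trivial over $S$.

\smallskip
\emph{Step 1: divisors extend.} We show that, after a finite \'etale cover of $S$, every divisor on $\cY_s$ with $s\in S'$ is homologically equivalent to the restriction of a $\bQ$-divisor on $\cY$.

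Let $\bI$ be the local system on $S$ of flat sections of $\wedge^2V$ over $\cU_s$. The decomposition $V=V_0\oplus V_1$ is topological, so it is defined over $\cU$. It respects the Hodge structures at one point, and hence everywhere by the theorem of the fixed part. The two summands have no common constituent on $\cU_s$, so $\bI=\bI_0\oplus\bI_1$ with $\bI_j\subseteq\wedge^2V_j$.

By Lemma \ref{l:picard}, $\bI_1$ has type $(1,1)$ at one point, and hence everywhere. The period map of $V_0$ is algebraic, and it takes finitely many values over $S'$ because $\fA$ is finite. So it is constant, and the Hodge decomposition of $\bI_0$ is flat. Thus the rational $(1,1)$-classes form a local subsystem of $\bI$.

Let $\bH$ be the local system with fibres $H^2(\cY_s,\bQ)$, and let $\bH'\subseteq\bH$ be the preimage of this subsystem. By Lemma \ref{l:hodge}, $\bH$ is a pure polarisable variation, and $\bH'_s$ is the span of the divisor classes for every $s\in S'$. The polarisation is definite on $\bH'$, so $\bH'$ becomes constant on a finite \'etale cover. Its sections are Hodge classes at one point. By the global invariant cycle theorem, they come from Hodge classes on a smooth compactification of $\cY$, and hence from divisors.

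\smallskip
\emph{Step 2: a minimal model.} By \cite[Theorem 2.12]{HX}, $\cY$ has a $\bQ$-factorial terminal good minimal model $\cX$ over $\cB$. After shrinking $S$, each $\cX_s$ is terminal, with canonical class nef over $\cB_s$.

Let $M\to\cB_s$ be a conical system giving a point $s\in S'$. By the negativity lemma, the birational map $\cX_s\dashrightarrow M$ is crepant. So $K_{\cX_s}\sim_\bQ0$. Since $\cX_s$ is terminal, this map is also a birational contraction.

It follows that the birational morphism from the relative canonical model of $\cX$ to $\cB$ is finite over $\cB_s$ for a dense set of $s$. After shrinking $S$, it is an isomorphism. Hence $K_\cX\sim_\bQ0$ over $\cB$, and Proposition \ref{p:models} gives $\Gamma$ and the maps $\varphi_i$.

\smallskip
\emph{Step 3: restriction to fibres.} Call an open subset of a variety over $S$ \emph{large} if its complement has codimension at least two in every fibre. Shrink $S$ so that the fibres of the $\cX_i$ are normal and irreducible. Shrink it further so that each of the following maps is a morphism on a large open subset, and has an inverse which is an open immersion on a large open subset:
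\begin{itemize}
\item the contraction $\cY\dashrightarrow\cX$ and the contractions $\varphi_i$;
\item the generators of $\Gamma$ and their inverses.
\end{itemize}
This is possible because the list is finite. Every element of $\Gamma$ is then an isomorphism between large open subsets. So every map $\varphi_i\circ g$ has the two properties just stated.

Let $M$ and $s$ be as in Step 2, and let $L$ be an ample divisor on $M$. By Step 1, the pullback of $L$ to $\cY_s$ is homologically equivalent to the restriction of a $\bQ$-divisor on $\cY$. On a common resolution of $\cY_s$ and $M$, the difference is numerically trivial. So it descends to a numerically trivial $\bQ$-Cartier divisor on $M$, as $M$ has rational singularities \cite[12.1.4]{KM}. Adding this divisor to $L$ preserves ampleness. Pushing forward to $\cX$, we obtain a $\bQ$-divisor $\cD$ such that $\cD_s$ is the pullback of an ample divisor under $\cX_s\dashrightarrow M$. Thus $M$ is the $\Proj$ of the section ring of $\cD_s$.

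The divisor $\cD$ is ample on the general abelian fibre, so it is relatively big. Let $\varphi=\varphi_i\circ g$ be its ample model. Then $\cD\sim_\bQ\varphi^*\cH+\cE$, where $\cH$ is ample and $\cE$ is effective and $\varphi$-exceptional. By our choice of $S$, this formula restricts to $\cX_s$, the map $\varphi_s$ is a birational contraction, and $\cE_s$ is $\varphi_s$-exceptional. So the $\Proj$ of the section ring of $\cD_s$ is also $(\cX_i)_s$.

Hence $M\simeq(\cX_i)_s$ over $\cB_s$. There are finitely many $\cX_i$, so the theorem is proved. \qed

\section{Completion of the proof of the main global results}

\subsection{Changing the flat part}

\begin{prop}\label{p:flat}
There is a finite set $\fA_r$ of abelian varieties with the following property. The total space of every conical system of rank $r$ is homeomorphic to that of a conical system of rank $r$ with flat part in $\fA_r$. If the first is smooth, then so is the second, and they are diffeomorphic.
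\end{prop}
\begin{proof}
Let $B'\to B$ be the finite cover given by the universal cover of $B^{\reg}$, with Galois group $\Phi$. Let $M'$ be the normalisation of the main component of $M\times_BB'$. Since $h$ is equidimensional, $M'\to M$ is \'etale in codimension one. So $M'$ has symplectic singularities. After replacing $\bGm$ by a finite cover, its action lifts and commutes with $\Phi$. Then $M'\to B'$ is a conical system in which $A_0$ is a constant abelian subscheme, and $M=M'/\Phi$. We continue to write $\ell$ for the weight. Let $\fa=\Lie A_0$.

Restricting $\lambda$ to $\fa$ gives an $\fa^*$-valued function $x$ on the preimage of $B^\circ$ in $B'$. It is homogeneous, and it is locally bounded on $B'$ by Lemma \ref{l:norms}. So it extends to a morphism $x:B'\to\fa^*$. By \eqref{e:lambda}, the Hamiltonian vector field of $\langle x,v\rangle$ is the translation field $v$, for every $v\in\fa$. These fields are regular on $M'$ and tangent to the compact fibres. Hence the translation action of $A_0$ extends to $M'$, with moment map $x$.

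By the Nishi--Matsumura theorem \cite{Brion}, a normal quasi-projective variety with a faithful action of $A_0$ has an equivariant morphism to a quotient of $A_0$ by a finite subgroup. So there are $n\geq1$ and $\alpha:M'\to A_0$ with $\alpha(a\cdot m)=na+\alpha(m)$. Replacing $\alpha$ by the sum of its $\Phi$-conjugates, we may assume that it is $\Phi$-equivariant. It is $\bGm$-invariant, since morphisms $\bGm\to A_0$ are constant.

Regard $y\in\fa^*$ as an invariant form on $A_0$, and let $Y_y$ be the vector field on $M'$ which is $\sigma$-dual to $\alpha^*y$. Then $Y_y(x)=\pm ny$. For $y'\in\fa^*$, the regular function $(\alpha^*y')(Y_y)$ has degree $-\ell<0$, so it vanishes. Thus all symplectic pairings among the fields $v$ and $Y_y$ are constant, and these fields commute.

The field $Y_y$ induces a derivation of negative degree on $\cO(B')$, which is locally nilpotent. So its flow is complete on $B'$, and hence on $M'$ by properness. We obtain a holomorphic symplectic action of $T^*A_0=A_0\times\fa^*$ on $M'$. Under $(\alpha,x):M'\to T^*A_0$, it covers a transitive action with stabiliser $A_0[n]$.

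Let $M''$ be the fibre of $(\alpha,x)$ over the origin, and let $B''=x^{-1}(0)$. Then $M'\simeq(T^*A_0\times M'')/A_0[n]$ and $B'\simeq\fa^*\times B''$ as analytic spaces. The two factors of the product are symplectically orthogonal. In particular, each component of $M''$ is an algebraic variety with symplectic singularities, stable under $\bGm$. The map $h$ becomes
\begin{equation}\label{e:split}
(T^*A_0\times M'')/(A_0[n]\rtimes\Phi)\longrightarrow(\fa^*\times B'')/\Phi,
\end{equation}
where the finite groups act diagonally and algebraically.

Now replace the complex structure of the real torus $A_0$ by any $\Phi$-invariant one which makes it an abelian variety $A_0'$. Formula \eqref{e:split} with $A_0'$ in place of $A_0$ defines a new conical system. Both $T^*A_0$ and $T^*A_0'$ are equivariantly identified with the real cotangent bundle of the torus. So the new system is homeomorphic to $h$, and its flat part is $A_0'$. If $M$ is smooth, then $M'\to M$ is \'etale by purity. In that case $M''$ is smooth, the finite group acts freely, and the homeomorphism is a diffeomorphism.

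The groups $\mathrm{GL}_{2j}(\bZ)$ with $j\leq r$ have finitely many conjugacy classes of finite subgroups. For each class which preserves some structure of abelian variety on $\bR^{2j}/\bZ^{2j}$, choose one such structure. Let $\fA_r$ be the resulting set.
\end{proof}

Theorem \ref{t:main} follows from Proposition \ref{p:flat}, Theorem \ref{t:bounded} with $\fA=\fA_r$, and the first fact in Notation \ref{n:bounded}. \qed

\subsection{Proof of Corollary \ref{c:hitchin}}\label{ss:hitchin}
Let $M$ be a connected component of dimension $2r>0$. The stack of stable strongly parabolic Higgs bundles is an open substack of the cotangent stack of the stack of parabolic bundles. It is Deligne--Mumford, and hence smooth and symplectic. Scaling the Higgs field gives the form weight one. So its coarse space $M$ is locally a finite symplectic quotient, and it has symplectic singularities \cite{Beauville}. The space $M$ is quasi-projective \cite{KSZ}. The Hitchin map is proper, and its components Poisson commute \cite{BKV}.

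Let $h:M\to B$ be the Stein factorisation of the Hitchin map. Then $B$ is a normal affine cone, and $\dim B\leq r$ by commutativity. The fibre over $0$ is proper and $\bGm$-stable. So it is a union of repelling sets, on which a form of positive weight vanishes. It therefore has dimension at most $r$. By semicontinuity and the $\bGm$-action, so does every fibre. Hence $\dim B=r$ and all fibres have dimension $r$.

On the stack, the general fibre is smooth and Lagrangian. An automorphism of one of its points acts trivially on the normal space, and hence by duality on the tangent space. So the coarse space is smooth along this fibre. The Hamiltonian fields commute and trivialise its tangent bundle, so the fibre is an abelian variety. Thus $h$ is a conical system, and Theorem \ref{t:main} applies. \qed

\end{document}
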